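\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\Wm}{\mathbb{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ent}{Ent}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\title[The Batchelor Scale in Time-Correlated Flows]{The Batchelor Scale Conjecture for Time-Correlated Flows with Finitely Many Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

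\begin{abstract}
We consider a passive scalar on the two-dimensional torus whose velocity has finitely many Fourier modes, all of which are forced by white noise. Examples are the stochastic Stokes equations and Galerkin truncations of the stochastic Navier--Stokes equations. We prove that, for every nonzero initial condition, the almost sure exponential decay rate of the scalar is bounded by a constant which does not depend on the diffusivity. Together with the known bound in the other direction, this establishes the Batchelor scale conjecture for these models. The proof multiplies the scalar by a complex exponential of the stream function, which turns the forcing of the velocity into a white-in-time potential. This shows that low modes can lose only a small fraction of what they can gain from high modes.

\smallskip
\noindent\textbf{Keywords:} passive scalar, Batchelor scale, Lyapunov exponent, Galerkin Navier--Stokes.

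\medskip
\noindent\textbf{2020 MSC: 35Q35, 37H15, 60H10, 76F25.}
\end{abstract}

\maketitle

\section{Introduction}
We are interested in the advection--diffusion equation
\begin{equation}\label{eq:scalar}
 \partial_t\theta_t+\nabla^\perp\psi_t\cdot\nabla\theta_t=\kappa\Delta\theta_t
\end{equation}
on $\T^2=(\R/2\pi\Z)^2$. Here $\psi_t$ is a random stream function, $\nabla^\perp=(\partial_2,-\partial_1)$, $\kappa\in(0,1]$ is the diffusivity, and $\theta_0$ lies in the space $L^2_0$ of real square-integrable functions with mean zero. We write $\|\cdot\|$ for the $L^2$ norm with respect to normalized Lebesgue measure. By the energy identity, the Lyapunov exponent of the solution is
\begin{equation}\label{eq:lambda}
 \lambda_\kappa\coloneqq\lim_{t\to\infty}\frac1t\ln\|\theta_t\|=-\lim_{t\to\infty}\frac\kappa t\int_0^tN(s)^2\dd s\,,\qquad N(t)\coloneqq\frac{\|\nabla\theta_t\|}{\|\theta_t\|}\,.
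\end{equation}

Batchelor \cite{Batchelor} predicted that stirring by a smooth chaotic flow stops refining the scalar at the length scale $\kappa^{1/2}$. In view of \eqref{eq:lambda}, this prediction takes the form $-\lambda_\kappa\asymp1$ as $\kappa\to0$, and it is known as the Batchelor scale conjecture \cite{MD,HPRY}. The inequality $\lambda_\kappa\le-c$ was proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} for several stochastic fluid models, including the finite-dimensional Stokes and Galerkin Navier--Stokes systems.

Much less is known about the inequality $\lambda_\kappa\ge-C$. For general bounded flows one only has a double exponential lower bound on $\|\theta_t\|$ \cite{Poon,MD}, and faster than exponential decay can occur \cite{Rowan}. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} bound the top Lyapunov exponent from below by $-C_q\kappa^{-q}$, for any $q>3$, when the velocity solves the Navier--Stokes equations with power-law noise on all modes. They expect that the correct power is $q=0$, and they note that their method excludes Galerkin truncations and systems with finitely many forced modes. Bounds which are uniform in $\kappa$ have been obtained for velocities that are white in time, by Chemnitz and Chemnitz \cite{CC} for four modes and by Stacy \cite{Stacy} for any finite set of modes containing two nonparallel vectors. Both papers apply It\^o's formula to the logarithm of the norm of a few Fourier coefficients of $\theta_t$. When the velocity is continuous in time these coefficients are differentiable, so there is no It\^o correction.

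In this paper we prove the uniform bound for velocities that are continuous in time. Let $I\subset\Z^2\setminus\{0\}$ be finite with $I=-I$, let $e_k(x)=e^{ik\cdot x}$, and let $E$ be the space of real trigonometric polynomials with frequencies in $I$. The stream function solves
\begin{equation}\label{eq:sde}
 \mathrm d\psi_t=b(\psi_t)\dd t+\mathrm dW_t\,,\qquad W_t=\sum_{k\in I}\sigma_kW^k_te_k\,,
\end{equation}
where $\sigma_k=\sigma_{-k}>0$ and the $W^k=\overline{W^{-k}}$ are complex Brownian motions with $[W^k,W^l]_t=t\Id_{k=-l}$. Thus $W$ is a standard Brownian motion in $E$ for the norm $|z|^2=\sum_k|\hat z(k)|^2/\sigma_k^2$. We assume that $b\colon E\to E$ is locally Lipschitz, grows at most polynomially, and satisfies
\begin{equation}\label{eq:dissipative}
 (z,b(z))_*\le C-c\,(z,z)_*
\end{equation}
for some inner product $(\cdot,\cdot)_*$ on $E$ and some $c,C>0$.

\begin{theorem}\label{thm:main}
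Suppose that $I$ contains two nonparallel vectors. There is a constant $C$, depending only on $I$, $(\sigma_k)$ and $b$, such that for all $\kappa\in(0,1]$, $\psi_0\in E$ and $\theta_0\in L^2_0\setminus\{0\}$, the limit \eqref{eq:lambda} exists and satisfies
\[
 \lambda_\kappa\ge-C\quad\text{a.s.}
\]
\end{theorem}

\begin{remark}
Let $P_I$ denote the Fourier projection onto $I$. The theorem applies to the Stokes drift $b(\psi)=\nu\Delta\psi$ and to the Galerkin Navier--Stokes drift
\[
 b(\psi)=\nu\Delta\psi-\Delta^{-1}P_I(\nabla^\perp\psi\cdot\nabla\Delta\psi)
\]
for every $\nu>0$, since \eqref{eq:dissipative} holds for the energy inner product. If $I=\{0<|k|_\infty\le M\}$ with $M\ge3$, then \cite[Theorem 1.3 and Section 1.3]{BBPS} gives $\lambda_\kappa\le-c$ for both systems and all small $\kappa$. Hence the conjecture holds for them: there are deterministic $c,C>0$ such that, for small $\kappa$,
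\[
 \frac c\kappa\le\lim_{t\to\infty}\frac1t\int_0^t\frac{\|\nabla\theta_s\|^2}{\|\theta_s\|^2}\dd s\le\frac C\kappa\quad\text{a.s.}
\]
\end{remark}

\begin{remark}
The hypothesis on $I$ is necessary. If every $k\in I$ is parallel to $n$, then $\theta_0=\cos(n\cdot x)$ gives $\lambda_\kappa=-\kappa|n|^2$. Our proof also uses that the dimension is two and that every mode of the velocity is forced. It does not cover the untruncated Navier--Stokes equations with degenerate forcing.
\end{remark}

To describe the proof, let $X(t)$ be the logarithm of the size of finitely many low modes of $\theta_t$, and let $G$ be the amount by which the logarithm of a weighted norm of $\theta_t$ exceeds $X(t)$. We show that when $G$ is large, $X$ is unlikely to fall by more than $o(G)$ in unit time, while it rises by an amount of order $G$ with positive probability. Since $X$ is bounded above, its gains cannot exceed its losses on average. This bounds the average of $G$, and therefore the average loss.

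Section~\ref{sec:key} proves the estimate on losses and gains, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. Appendix~\ref{sec:app} contains the facts about subharmonic functions that we need, as well as the existence of the limit \eqref{eq:lambda}. Unless we say otherwise, $c$, $C$ and the constants in $\lesssim$ depend only on $I$, $(\sigma_k)$ and $b$.

\section{Key Estimate}\label{sec:key}
Fix nonparallel $k^1,k^2\in I$ and set
\begin{equation}\label{eq:S}
 S\coloneqq\Big\{m+\sum_{k\in I}a_kk\ \Big|\ m\in\Z^2\cap\big([1,2)k^1+[1,2)k^2\big),\ a_k\in\{0,1\}\Big\}\,.
\end{equation}
For $r\ge0$ let $\|f\|_r^2\coloneqq\sum_ne^{-2r|n|}|\hat f(n)|^2$, with inner product $(\cdot,\cdot)_r$. Note that these norms decrease with $r$. We write
\[
 X(t)\coloneqq\ln\|P_S\theta_t\|\,,\qquad X_r(t)\coloneqq\ln\|\theta_t\|_r\,.
\]
This section is devoted to the following statement.

\begin{lemma}\label{lem:key}
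There is $a_0\ge1$, and for every $R\ge2$ there is $r>0$, with the following property. For all $K_0,\varepsilon>0$ there are $G_0,\pi_0>0$ such that, whenever $|\psi_0|\le R-1$, $G\ge G_0$ and $\kappa G\le K_0$:
\begin{enumerate}
\item If $X_r(0)-X(0)\le G$, then
\[
 \Prb\Big(X(1)<X(0)-\varepsilon G\,,\ \sup_{t\le1}|\psi_t|\le R\Big)\le\varepsilon\,.
\]
\item If $X_r(0)-X_{a_0}(0)\le G$, then $\Prb\big(X(1)\ge X_{a_0}(0)-\varepsilon G\big)\ge\pi_0$.
\end{enumerate}
\end{lemma}

We begin with two deterministic lemmas. For $w\in L^1([0,1];E)$ and a possibly time-dependent $\kappa\ge0$, let $T_\kappa(w)$ be the time-one solution operator of \eqref{eq:scalar} with stream function $w$. Let $T^J_\kappa(w)$ be the solution operator of the Galerkin truncation to $|n|\le J$. The latter is also defined, and holomorphic, for complex $\kappa$ and for $w$ with values in the complexification $E_\C$.

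If $u$ is a real divergence-free field, then
\begin{equation}\label{eq:comm}
 |\Re(u\cdot\nabla f,f)_r|\le r\sum_k|k|e^{r|k|}|\hat u(k)|\,\sum_n|n|e^{-2r|n|}|\hat f(n)|^2\,.
\end{equation}
Indeed, put $g_n=e^{-r|n|}\hat f(n)$. Since $u\cdot\nabla$ is skew-adjoint on $L^2$,
\[
 \Re(u\cdot\nabla f,f)_r=\Re\sum_{n,k}i(\hat u(k)\cdot n)\big(e^{r|n-k|-r|n|}-1\big)g_{n-k}\overline{g_n}\,,
\]
and $|\hat u(k)\cdot n|\le|\hat u(k)||n|^{1/2}|n-k|^{1/2}$ because $\hat u(k)\cdot k=0$. For complex divergence-free $u$, the same bound holds without the factor $r|k|$. As long as $r(t)$ stays in a fixed bounded interval, solutions of the truncated equation therefore satisfy
\begin{equation}\label{eq:energy}
 \frac{\mathrm d}{\mathrm dt}\|\theta_t\|_{r(t)}\le0\qquad\text{if}\quad r'\ge C\big(r|\Re w|+|\Im w|\big)+J(\Re\kappa)^-\,.
\end{equation}
For real $w$ and $\kappa\ge0$ this also holds without truncation.

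\begin{lemma}\label{lem:tube}
For every $R\ge1$ there is $r=r(R)\in(0,1)$ such that, if $\int|\Re w|\le R$:
\begin{enumerate}
\item $\|T^J_\kappa(w)f\|_1\le\|f\|_r$ whenever $\int\big(|\Im w|+J(\Re\kappa)^-\big)\le r$.
\item $\|T_\kappa(w)f-T^J_\kappa(w)f\|_1\le C_Re^{-rJ}\|f\|_r$ whenever $w$ is real and $\kappa\ge0$.
\end{enumerate}
For $\kappa\ge0$, the map $w\mapsto P_ST_\kappa(w)f$ extends holomorphically to $\{\int|\Re w|<R,\ \int|\Im w|<r\}$, where it is bounded by $C\|f\|_r$. For some $c_1>0$ it also extends to $\{\int|w|<c_1\}$, where it is bounded by $C\|f\|_1$.
\end{lemma}

\begin{proof}
For (1), take equality in the condition in \eqref{eq:energy}, with $r(0)=r$. Then $r(1)\le Ce^{CR}r\le1$ for small $r$. For (2), let $r_1=e^{-CR}$. By \eqref{eq:energy}, the truncated solution is bounded in $\|\cdot\|_{r_1/2}$ by $\|f\|_{r_1^2/2}$. The difference of the two solutions solves the full equation with an initial condition and a source supported in $|n|>J$. Their $\|\cdot\|_{r_1}$ norms are at most $C_Re^{-r_1J/4}\|f\|_{r_1^2/2}$, multiplied by $|w_t|$ in the case of the source. Duhamel's formula and \eqref{eq:energy} give (2) for $r\le r_1^2/4$.

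On the two domains in the last assertion, the maps $P_ST^J_\kappa(\cdot)f$ obey the stated bounds, by (1) and by \eqref{eq:energy} with $r(0)=1$ and $r(1)\le2$. They converge for real $w$ as $J\to\infty$, so Vitali's theorem applies.
\end{proof}

The next lemma says that a small control moves an exponentially small part of any mode into $S$.

\begin{lemma}\label{lem:control}
For every $\eta>0$ there is $a=a(\eta)\ge1$ with the following property. For all $\kappa\in[0,1]$, $f\in L^2_0$ and $n\ne0$, there is $v\in C^1_c((0,1);E)$ with $\|v\|_{C^1}\le\eta$ and
\[
 \|P_ST_\kappa(v)f\|\ge|\hat f(n)|\,e^{-a|n|-a\kappa|n|^2}\,.
\]
There is also such a $v$, depending measurably on $f$, with $\|P_ST_0(v)f\|\ge\|f\|_a$.
\end{lemma}

\begin{proof}
Write $n=xk^1+yk^2$ and assume by symmetry that $|x|\ge|y|$. Let $L=\lceil|x|\rceil\lesssim|n|$. Choose $x_0,y_0\in[1,2)$ congruent to $x,y$ modulo $1$, so that $n_0=x_0k^1+y_0k^2\in S$. Fix smooth probability densities $\chi_1,\chi_2,\chi_3$ with disjoint compact supports, lying in this order in $(0,1)$, and consider
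\begin{align*}
 v={}&\chi_1\,(z_1e_{k^2}+z_1'e_{-k^2})+\chi_2\,(z_2e_{k^1}+z_2'e_{-k^1})\\
 &+\chi_3\,(z_3e_{-k^1}+z_3'e_{k^1}+z_4e_{-k^2}+z_4'e_{k^2})\,.
\end{align*}
This is real when $z'=\bar z$. Let $F(z,z')$ be the $n_0$-th Fourier coefficient of $T_\kappa(v)e_n$. By Lemma~\ref{lem:tube}, $F$ is holomorphic and bounded by $C$ on a fixed ball in $\C^8$.

Put $L_1=y_0+L-y$ and $L_2=x_0+L-x$, which are integers in $[1,4L]$. We compute the Taylor coefficient of $z_1^{L_1}z_2^{L_2}z_3^Lz_4^L$ by iterating Duhamel's formula and using
\[
 -\nabla^\perp e_k\cdot\nabla e_m=(k^\perp\cdot m)e_{m+k}\,,\qquad k^\perp=(k_2,-k_1)\,.
\]
The result is a sum over lattice paths. In the coordinates $(x,y)$, each path goes straight to $(x,y_0+L)$, then straight to $(x_0+L,y_0+L)$, and then monotonically to $(x_0,y_0)$. The weights $k^\perp\cdot m$ on the first two legs have modulus at least $cL$. On the third leg both coordinates stay positive, so all paths contribute with the same sign, and the alternating path has weight at least $(L!)^2$ in modulus. The heat semigroup contributes a factor between $e^{-C\kappa L^2}$ and $1$. Hence the coefficient has modulus at least
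\[
 \frac{(cL)^{L_1}}{L_1!}\,\frac{(cL)^{L_2}}{L_2!}\,\frac{(L!)^2}{(2L)!}\,e^{-C\kappa L^2}\ge e^{-C|n|-C\kappa|n|^2}\,.
\]
By Cauchy's estimate, $\sup|F|$ over a smaller fixed ball satisfies a bound of the same form. The two-constants theorem, applied to one real coordinate at a time, then gives a real $v$ with $\|v\|_{C^1}\le\eta$ and $|F|\ge e^{-a|n|-a\kappa|n|^2}$.

Now translate $v$ in space by $\xi\in\T^2$. The $n_0$-th coefficient of $T_\kappa(v)f$ becomes a function of $\xi$ which has $\hat f(n)F$ as one of its Fourier coefficients. So some translate satisfies the first claim. The second follows by maximizing over $n$, increasing $a$, and selecting a maximizer in the compact family of controls that we used.
\end{proof}

The probabilistic input is an It\^o inequality for $e^{i\tau\psi_t}\theta_t$. Let $S_0=S$ and $S_{m+1}=S_m+I$. By \eqref{eq:S},
\begin{equation}\label{eq:neighbor}
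 n\in S_m\,,\ k\in I\quad\Longrightarrow\quad n+k\in S_m\ \text{ or }\ n-k\in S_m\,,
\end{equation}
and in particular $S_m\subset S_{m+1}$. Sets of the form \eqref{eq:S}, and the use of \eqref{eq:neighbor} to give a sign to an It\^o correction, are due to Stacy \cite[Lemmas 2.2 and 2.3]{Stacy}, following \cite{CC}. Inequality \eqref{eq:half} below is the analogue of that computation for a random potential. Given $\tau\ge1$, $p\in(0,1]$ and $G\ge1$, define
\[
 U_m(f,y)\coloneqq\big(\|P_{S_m}(e^{i\tau y}f)\|^2+e^{-2G}\big)^{p/2}\,,\qquad\Phi\coloneqq\sum_{m\ge0}2^{-m-1}U_m
\]
for $f\in L^2$ and $y\in E_\C$.

\begin{lemma}\label{lem:ito}
There is $c_0>0$ such that the following holds. Suppose that $\psi$ is a standard Brownian motion in $E$, $R\ge1$ and $\kappa R^2\le c_0p$. Then
\[
 \Phi(\theta_t,\psi_t)+C\big(p\tau^2+R^2(\tau^{-1}+\kappa)^2\big)\int_0^t\sum_{m\ge0}2^{-m}(m+1)^2U_m(\theta_s,\psi_s)\dd s\,,
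\]
stopped when $|\psi_t|$ reaches $R$, is a submartingale.
\end{lemma}

\begin{proof}
Let $\vartheta=e^{i\tau\psi}\theta$, with Fourier coefficients $\vartheta_n$. Since $\nabla^\perp\psi\cdot\nabla\psi=0$,
\begin{equation}\label{eq:gauge}
 \mathrm d\vartheta=\Big[-\nabla^\perp\psi\cdot\nabla\vartheta+\kappa(\nabla-i\tau\nabla\psi)^2\vartheta-\frac{\tau^2}2\sum_k\sigma_k^2\,\vartheta\Big]\mathrm dt+i\tau\vartheta\dd W\,.
\end{equation}
Put $v_m=U_m^{1/p}$ and $x_m=v_{m+1}/v_m\ge1$. The It\^o correction for $U_m$ is
\[
 \frac p2v_m^{p-2}\big(\Sigma_m-(2-p)Q_m\big)\,,\qquad\Sigma_m=\tau^2\sum_{k\in I}\sigma_k^2\sum_{n\in S_m}|\vartheta_{n-k}|^2\,,
\]
where
\[
 Q_m=\frac{\tau^2}{4v_m^2}\sum_{k\in I}\sigma_k^2\,\Big|\sum_{n\in S_m}\big(\overline{\vartheta_n}\vartheta_{n-k}-\vartheta_n\overline{\vartheta_{n+k}}\big)\Big|^2\,.
\]
In the inner sum, the terms with both indices in $S_m$ cancel. What remains is a sum over $\{n\in S_m\mid n-k\notin S_m\}$ and a sum over $\{n\in S_m\mid n+k\notin S_m\}$. These sets are disjoint by \eqref{eq:neighbor}. By the Cauchy--Schwarz inequality, the squared modulus is therefore at most $v_m^2\sum_{n\in S_m}(|\vartheta_{n-k}|^2+|\vartheta_{n+k}|^2)$, and so
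\begin{equation}\label{eq:half}
 2Q_m\le\Sigma_m\,.
\end{equation}
Thus the It\^o correction is at least $\frac14p^2v_m^{p-2}\Sigma_m\ge cp^2\tau^2U_m(x_m^2-1)$.

The projection onto $S_m$ of the bracket in \eqref{eq:gauge} has norm at most a constant times
\[
 \tau^2(m+1)^2v_m+(m+1)R(1+\kappa\tau)v_{m+1}+\kappa\tau^2R^2v_{m+2}\,.
\]
Hence the drift of $U_m$ is at least
\[
 U_m\big[cp^2\tau^2x_m^2-Cp\tau^2(m+1)^2-Cp(m+1)R(1+\kappa\tau)x_m-Cc_0p^2\tau^2x_mx_{m+1}\big]\,.
\]
The third term in the bracket is at least $-\frac c2p^2\tau^2x_m^2-C(m+1)^2R^2(\tau^{-1}+\kappa)^2$. For the fourth we use $U_mx_mx_{m+1}\le U_mx_m^2+U_{m+1}x_{m+1}^2$. If $c_0$ is small, it is absorbed by the first term after summing against $2^{-m-1}$. All sums converge, and the local martingales are martingales, because $e^{-G}\le v_m\le\|\theta_0\|+1$.
\end{proof}

Lemma~\ref{lem:ito} only gives a lower bound in expectation. To obtain one with high probability, we will prove a similar bound after conditioning the path of $\psi$ on an arbitrary event of positive probability. Conditioning adds a drift to $\psi$. We concentrate this drift into jumps, which barely change $\Phi$, and then use analyticity to spread each jump over a short time.

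Let $\Wm_z$ be the law of $z+W$ on $[0,1]$, and let $\Ent(Z)$ be the relative entropy of the law of a process $Z$ with respect to $\Wm_z$. We recall three standard facts, see \cite{Follmer,Lehec}. First, a process $Z$ with law $\Wm_z(\cdot\mid\mathcal A)$ can be written in its own filtration as
\begin{equation}\label{eq:follmer}
 Z_t=z+B_t+\int_0^t\beta_s\dd s\,,\qquad\E\int_0^1|\beta_s|^2\dd s=2\ln\frac1{\Wm_z(\mathcal A)}\,,
\end{equation}
where $B$ is a Brownian motion and $\beta$ is adapted. Second, every process of the form $z+B+\int\beta$, in any filtration, has entropy at most $\frac12\E\int|\beta|^2$. Third,
\begin{equation}\label{eq:entropy}
 \Prb(Z\in\mathcal E)\le\frac{\Ent(Z)+1}{\ln(1/\Wm_z(\mathcal E))}\,.
\end{equation}

Fix $R\ge2$, $K_0>0$ and $\varepsilon,q\in(0,1/10)$, and let $r=r(R+4)$ be given by Lemma~\ref{lem:tube}. Suppose that $|z|\le R-1$, that $v\in C^1_c((0,1);E)$ satisfies $\|v\|_{C^1}\le1$, and that
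\begin{equation}\label{eq:setting}
 \kappa G\le K_0\,,\qquad\|\theta_0\|_r\le e^G\,,\qquad\|P_ST_0(v)\theta_0\|\ge1\,.
\end{equation}
Define
\[
 [f]\coloneqq\frac1{2G}\ln\big(\|P_Sf\|^2+e^{-2G}\big)\,,\qquad h(w)\coloneqq[T_\kappa(w)\theta_0]\,.
\]
For large $G$, the function $h$ is continuous and plurisubharmonic, with values in $[-1,2]$, on the tube $\{\|\Re w\|_\infty<R+4,\ \|\Im w\|_\infty<r\}$.

\begin{lemma}\label{lem:coupling}
There are $c_*,H>0$, depending only on $R,K_0,\varepsilon,q$, and for every $\eta>0$ there are $G_0,H'$, depending in addition on $\eta$, such that the following holds. Assume \eqref{eq:setting} with $G\ge G_0$, and let $\mathcal A$ be a set of paths bounded by $R$ with $\Wm_z(\mathcal A)\ge q$. Then there are processes $Z$ and $Z'$ such that $Z$ has law $\Wm_z(\cdot\mid\mathcal A)$ and
\begin{align}
 &\Ent(Z')\le H'\,,&&\Prb\big(h(Z')\ge-3\varepsilon\,,\ \|Z'\|_\infty\le H'\big)\ge c_*\,.\label{eq:coupling1}
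\intertext{If $v=0$, then moreover}
 &\Ent(Z')\le H\,,&&\Prb\big(h(Z')\ge-3\varepsilon\,,\ \|Z'-Z\|_\infty\le\eta\big)\ge c_*\,.\label{eq:coupling2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\eta\le r/2$. Set
\[
 K=\max\big(1,(R+1)^2K_0/c_0\big)\,,\quad p=K/G\,,\quad\gamma=\tfrac12(1-e^{-K\varepsilon})\,,\quad c_*=\tfrac12\gamma e^{-2K}\,.
\]
The remaining parameters are chosen in the order $\tau,\rho_1,M,\eta_1,G_0$, and the first two do not depend on $\eta$. The notation $o(1)$ refers to $G\to\infty$ with the others fixed.

Multiplication by $y\in E_\C$ has norm at most $C_a|y|$ for $\|\cdot\|_a$, so
\begin{equation}\label{eq:gaugebound}
 \|P_{S_m}(e^{i\tau y}f)\|\le e^{C_a(m+1+\tau|y|)}\|f\|_a\,.
\end{equation}
If $\|f\|_1\le e^G$, $|y|\le\sqrt G$ and $G$ is large, it follows that
\begin{equation}\label{eq:Phibounds}
 U_m(f,y)\le e^{2K}(3/2)^m\,,\qquad e^{-K}\le\Phi(f,y)\le2e^{2K}\,.
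\end{equation}
Fix $\tau$ so large that, under \eqref{eq:Phibounds}, the integral term in Lemma~\ref{lem:ito} with radius $R+1$ is at most $\gamma/4+o(1)$ up to time $1$.

Write $Z$ as in \eqref{eq:follmer} and let $B'$ be an independent Brownian motion. For an integer $M\ge2$, put $\delta=1/M$, $t_j=j\delta$, and $B_j(s)=B_{t_j+s}-B_{t_j}$ for $s\in[0,\delta]$. Define $B_j'$ in the same way. Let $\Omega$ be the event that
\[
 \delta+\|B_j\|_\infty+\|B'_j\|_\infty+\int_{t_j}^{t_{j+1}}|\beta|\le\frac\eta{20}\qquad\text{for all }j<M\,.
\]
By \eqref{eq:follmer}, we can fix $M$, independently of $\mathcal A$, such that $2e^{2K}\Prb(\Omega^c)\le\gamma/4$.

\smallskip
\emph{Step 1: a stream function with jumps.} Let $f_t$ solve \eqref{eq:scalar} from $f_0=T_0(v)\theta_0$, with the following stream function $y_t$. We set $y_{0-}=0$. At each time $t_j$ with $j\le M-2$, the process $y$ jumps to $Z_{t_j}+\xi_j$, where $|\xi_j|\le\delta$ is chosen below. At all other times $\mathrm dy=\mathrm dB$. Until $|y|$ reaches $R+1$ we have $\|f_t\|_1\le e^G$ by Lemma~\ref{lem:tube}, so \eqref{eq:Phibounds} holds. After that time we take $\xi_j=0$.

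To choose $\xi_j$ before that time, consider
\[
 \zeta\longmapsto\ln\Phi\big(f_{t_j},Z_{t_j}+\zeta(y_{t_j-}-Z_{t_j})\big)\,.
\]
This function is subharmonic, since sums of log-subharmonic functions are log-subharmonic. By \eqref{eq:Phibounds}, it is bounded independently of $G$ on $|\zeta|<\sqrt G/(4R)$. Lemma~\ref{lem:cartan}(2) gives a rational $\zeta\in[0,\delta/(3R)]$ at which its value is at least its value at $\zeta=1$, up to $o(1)$. Using the first such $\zeta$ in an enumeration, we obtain an adapted $\xi_j$ for which the jump decreases $\Phi$ by at most $o(1)$.

We have $\Phi(f_0,0)\ge1$ by \eqref{eq:setting}, and $|y|$ does not reach $R+1$ on $\Omega$. Applying Lemma~\ref{lem:ito} between the jumps, we get
\[
 \E\big[\Phi(f_1,y_1)\Id_\Omega\big]\ge1-\gamma/2-o(1)\,.
\]
Lemma~\ref{lem:control} provides a control $v'$, which is a function of $f_1$, with $\|v'\|_{C^1}\le\eta_1\le1$ and $\|P_ST_0(v')f_1\|\ge\|f_1\|_{a(\eta_1)}$. Let $h_0=[T_0(v')f_1]$. On $\Omega$ we have $h_0\le2$, and $\Phi(f_1,y_1)\le(1+o(1))e^{Kh_0}$ by \eqref{eq:gaugebound}. So $\E[e^{Kh_0}\Id_\Omega]\ge1-\gamma$ for large $G$, which implies
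\begin{equation}\label{eq:ideal}
 \Prb\big(\Omega\cap\{h_0\ge-\varepsilon\}\big)\ge2c_*\,.
\end{equation}

\smallskip
\emph{Step 2: spreading out the jumps.} Let $d_0=\xi_0$ and $d_j=\int_{t_{j-1}}^{t_j}\beta+\xi_j-\xi_{j-1}$ for $1\le j\le M-2$. For complex $|\rho|<1/2$ put $\alpha=\sqrt{1-\rho^2}$. We replace each block $[t_j,t_{j+1}]$ by two segments, each parametrized by $s\in[0,\delta]$. On the resulting interval $[0,2]$ we define a clock speed $\mu$ and a continuous path $Y^\rho$, started at $z$, as follows:
\[
\begin{array}{l|c|c}
 \text{segment}&\mu&\text{increment of }Y^\rho\\\hline
 \text{first, }j\le M-2&\rho^2&\rho\,(\rho B_j+\alpha B_j')(s)+sd_j/\delta\\
 \text{second, }j\le M-2&\alpha^2&\alpha\,(\alpha B_j-\rho B_j')(s)\\
 \text{first, }j=M-1&\alpha^2&\alpha B_j(s)\\
 \text{second, }j=M-1&\rho^2&\rho B_j'(s)
\end{array}
\]
For $j\le M-2$, the total increment over the block is $B_j(\delta)+d_j$, whatever the value of $\rho$. Hence, on $\Omega$, all values of $Y^\rho$ on a block lie within $\eta/2$ of all values of $Z$ on that block.

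Let $\tilde v$ equal $\delta^{-1}v(s/\delta)$ on the very first segment, $\delta^{-1}v'(s/\delta)$ on the very last, and $0$ elsewhere. Consider \eqref{eq:scalar} on $[0,2]$, started from $\theta_0$, with
\begin{equation}\label{eq:family}
 \text{stream function }\ \mu Y^\rho+\tilde v\qquad\text{and diffusivity }\ \kappa\mu\,.
\end{equation}
For $\rho=0$ its final value is $T_0(v')f_1$. For real $\rho\in(0,1/2)$, the time change $t=\int\mu$ maps each block onto $[t_j,t_{j+1}]$, and the final value is $T_\kappa(Z^\rho)\theta_0$, where $Z^\rho$ is the path $Y^\rho+\tilde v/\mu$ in the new time.

Truncate this equation at $J=4G/r$, and let $\tilde h(\rho)$ be the result of applying $[\,\cdot\,]$ to its final value. Lemma~\ref{lem:tube} applies on $[0,2]$ by rescaling time. On $\Omega$, the stream function in \eqref{eq:family} has $L^1$ norm at most $(1+2|\rho|^2)(R+1)+2$, and its imaginary part has $L^1$ norm at most $\eta+2|\rho|^2(R+1)$. Also $J\int(\Re\kappa\mu)^-\le4K_0|\rho|^2/r$. So there is $\rho_0=\rho_0(R,K_0)>0$ such that, on $\Omega$, the function $\tilde h$ is subharmonic on $|\rho|<\rho_0$ with values in $[-1,2]$. By Lemma~\ref{lem:tube}(2), we have $\tilde h(0)=h_0+o(1)$ and $\tilde h(\rho)=h(Z^\rho)+o(1)$ for $\rho\in(0,\rho_0)$.

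By Lemma~\ref{lem:cartan}(2), the average of $(\tilde h(0)-\tilde h(\rho))^+$ over $\rho\in[\rho_1,2\rho_1]$ is at most $C/\ln(\rho_0/\rho_1)$ on $\Omega$. Fix $\rho_1$ so that this is at most $c_*\varepsilon$. By Fubini's theorem, Markov's inequality and \eqref{eq:ideal}, there is a deterministic $\rho\in[\rho_1,2\rho_1]$ such that $Z'\coloneqq Z^\rho$ satisfies
\[
 \Prb\big(\Omega\cap\{h(Z')\ge-3\varepsilon\}\big)\ge c_*\,.
\]

\smallskip
\emph{Step 3: entropy.} For real $\rho$, the processes $\rho B_j+\alpha B'_j$ and $\alpha B_j-\rho B_j'$ are independent Brownian motions. They are independent of the history of $(Z,B')$ up to $t_j$, which determines $d_j$. The control $v'$ is determined by the history up to $t_{M-1}$ and by $B_{M-1}$, so it is known when the last segment starts. Therefore $Z'-z$ is a Brownian motion plus an adapted drift, and
\[
 \Ent(Z')\lesssim\frac{\E\sum_j|d_j|^2}{\rho_1^2\delta}+\frac{\|v\|_{C^1}^2+\eta_1^2}{(\rho_1^2\delta)^3}\lesssim\frac{\ln(1/q)}{\rho_1^2}+\frac{\|v\|_{C^1}^2+\eta_1^2}{(\rho_1^2\delta)^3}\,.
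\]
We take $\eta_1=\frac12\eta(\rho_1^2\delta)^2$. This proves \eqref{eq:coupling1}. If $v=0$, then the entropy is bounded independently of $\eta$, and $|\tilde v/\mu|\le\eta/2$. This proves \eqref{eq:coupling2}.
\end{proof}

We can now prove Lemma~\ref{lem:key}.

\begin{proof}
Take $a_0=a(1)$ from Lemma~\ref{lem:control}, $r=r(R+4)$ and $z=\psi_0$. If $\mathcal E$ is a set of paths on $[0,t]$ which are bounded by $R'$, then Girsanov's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:girsanov}
 \Prb(\psi\in\mathcal E)^2\le\exp\Big(t\sup_{|y|\le R'}|b(y)|^2\Big)\Wm_z(\mathcal E)\,,
\end{equation}
and the same holds with the two laws exchanged. It is therefore enough to estimate the Wiener measure of sets of bounded paths. Since $\varepsilon$ is arbitrary, we may replace $\varepsilon G$ by $5\varepsilon G$ in both claims.

For (1), normalize $X(0)=0$ and take $v=0$. For large $G$, the event in question is contained in $\mathcal A=\{w\mid\|w\|_\infty\le R,\ h(w)<-4\varepsilon\}$. Let $q>0$ be small and suppose that $\Wm_z(\mathcal A)\ge q$. Take $c_*,H$ from Lemma~\ref{lem:coupling}, and choose $q'\in(0,1)$ with
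\[
 \frac{q'}q+\frac{H+1}{\ln(1/q')}<c_*\,.
\]
Lemma~\ref{lem:lusin}, applied with $\varepsilon$ and $q'$, gives a number $\eta$ and an exceptional set $\mathcal B$. Apply Lemma~\ref{lem:coupling} with this $\eta$. By \eqref{eq:entropy}, we have $\Prb(Z\in\mathcal B)+\Prb(Z'\in\mathcal B)<c_*$. So \eqref{eq:coupling2} shows that $h(Z)\ge h(Z')-\varepsilon\ge-4\varepsilon$ with positive probability, which contradicts $Z\in\mathcal A$. Hence $\Wm_z(\mathcal A)<q$ for $G\ge G_0$.

For (2), normalize $X_{a_0}(0)=0$. Lemma~\ref{lem:control} gives a control $v$ for which \eqref{eq:setting} holds. Apply Lemma~\ref{lem:coupling} with $\mathcal A=\{\|w\|_\infty\le R\}$ and $\eta=1$. By \eqref{eq:coupling1} and \eqref{eq:entropy}, the set $\{w\mid h(w)\ge-3\varepsilon,\ \|w\|_\infty\le H'\}$ has Wiener measure at least $e^{-(H'+1)/c_*}$. On this set $X(1)\ge-5\varepsilon G$ for large $G$.
\end{proof}

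\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
In Lemma~\ref{lem:key}(2), the gain is measured in $\|\cdot\|_{a_0}$ while the error is measured in the stronger norm $\|\cdot\|_r$. To close the argument we need to compare these norms. The next lemma shows that, with positive probability, the flow converts one into the other.

\begin{lemma}\label{lem:doubling}
For every $R\ge1$ there is $\pi(R)\in(0,1/2]$ such that, for all $|\psi_0|\le R$, $\theta_0\ne0$ and $r\in(0,a_0]$,
\[
 \Prb\Big(|\psi_1|\le1\,,\ X_r(1)\ge X_{r/2}(0)-C-C\int_0^1\kappa N(t)^2\dd t\Big)\ge\pi(R)\,.
\]
\end{lemma}

\begin{proof}
The shear flows whose stream functions are multiples of $\cos(k^1\cdot x)$ or $\cos(k^2\cdot x)$ fix the origin, and their derivatives there generate $\mathrm{SL}_2(\R)$. By compactness, there are finitely many compositions $\varphi_i$ of such shears and a neighborhood $O$ of the origin such that every $\xi\in\R^2$ satisfies $\sup_O|D\varphi_i^{\mathsf T}\xi|\le|\xi|/16$ for some $i$.

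Given $n$, choose $i$ for $\xi=n$. Let $g=\chi\cdot(e_n\circ\varphi_i)$, where $\chi\in C_c^\infty(O)$ has integral $1$. For every $l\ge1$ we have $\|\Delta^lg\|\le\|\chi\|(|n|/16)^{2l}+C_l|n|^{2l-1}$. Taking $l$ and then $|n|$ large, we see that the part of $g$ at frequencies above $|n|/4$ has norm at most $1/2$. The inner product of $g$ with $e_n\circ\varphi_i$ is $1$, so the part of $e_n\circ\varphi_i$ at frequencies up to $|n|/4$ has norm at least $1/(2\|\chi\|)$. Thus
\[
 \max_i\|e_n\circ\varphi_i\|_{2r}\gtrsim e^{-r|n|/2}\,,
\]
and this also holds for the finitely many remaining $n$ because $r\le a_0$. Let $\varphi_i^\xi$ be the conjugate of $\varphi_i$ by the translation by $\xi\in\T^2$. Parseval's identity gives
\[
 \int\|\theta_0\circ\varphi_i^\xi\|_{2r}^2\dd\xi=\sum_n|\hat\theta_0(n)|^2\|e_n\circ\varphi_i\|_{2r}^2\,.
\]
Hence $\|\theta_0\circ\varphi_i^\xi\|_{2r}\gtrsim\|\theta_0\|_{r/2}$ for some $i$ and $\xi$.

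Let $w$ be a piecewise constant path of shears with $T_0(w)f=f\circ\varphi_i^\xi$, obtained by translating a fixed path for each $i$. Let $\phi_t$ be its flow map from time $1$ back to time $t$. These maps and their inverses are entire, with uniform bounds on each strip around $\T^2$. The function $f_t=\theta_t\circ\phi_t$ satisfies $f_0=\theta_0\circ\varphi_i^\xi$, $f_1=\theta_1$ and
\[
 \partial_tf+u\cdot\nabla f=\kappa\nabla\cdot(\mathsf A\nabla f)\,,
\]
where $u$ is divergence-free, $\sum_k|k|e^{2a_0|k|}|\hat u_t(k)|\lesssim|\psi_t-w_t|$ and $\sum_ke^{2a_0|k|}|\hat{\mathsf A}_t(k)|\lesssim1$. Put $r(t)=2r\exp(-C\int_0^t|\psi-w|)$. By \eqref{eq:comm},
\[
 \frac{\mathrm d}{\mathrm dt}\ln\|f_t\|_{r(t)}\ge-C\kappa\frac{\|\nabla f_t\|_{r(t)}^2}{\|f_t\|_{r(t)}^2}\ge-C\kappa\frac{\|\nabla f_t\|^2}{\|f_t\|^2}\ge-C\kappa N(t)^2\,,
\]
where the middle inequality holds because the weight decreases with $|n|$. If $\int_0^1|\psi-w|\le c$, then $r(1)\ge r$ and the desired inequality follows. By the support theorem and compactness in $(\psi_0,\xi)$, the probability that $\int_0^1|\psi-w|<c$ and $|\psi_1|<1$ is bounded below.
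\end{proof}

We now combine all the weights into one quantity. Let $A=2/\pi(1)$, $r_j=2^{-j}a_0$ and
\[
 G_r(t)\coloneqq1+\big(X_r(t)-X(t)\big)^+\,,\qquad\Gamma(t)\coloneqq\sum_{j\ge0}A^{-j}G_{r_j}(t)\,.
\]
Then $G_r\le C_r\Gamma$ for every $r>0$. Let also $L(t)\coloneqq\ln\|\theta_t\|-X(t)\ge0$. Jensen's inequality gives $X_r\ge\ln\|\theta\|-rN$, so
\begin{equation}\label{eq:LGamma}
 \Gamma\lesssim1+L\,,\qquad L\le\Gamma+a_0N\,.
\end{equation}
To control large velocities we use $V(z)\coloneqq\exp(\eta_*(z,z)_*)$, where $\eta_*>0$ is small. It satisfies
\begin{equation}\label{eq:V}
 \E V(\psi_t)^8\lesssim V(\psi_0)^{8e^{-ct}}\,,\qquad\Prb\Big(\sup_{t\le2}|\psi_t|\ge R\Big)\lesssim V(\psi_0)e^{-cR^2}\,.
\end{equation}
Indeed, by \eqref{eq:dissipative} and It\^o's formula, $V(\psi_s)^{8e^{c(s-t)}}$ has drift at most $Ce^{c(s-t)}$ for $s\le t$, and $V(\psi_s)$ has drift at most $C$.

The next lemma supplies the integrability which Lemma~\ref{lem:key} lacks, and it shows that the range $\kappa\Gamma>K_0$ is negligible.

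\begin{lemma}\label{lem:crude}
Let $\theta_0\neq0$ be smooth.
\begin{enumerate}
\item Let $R\ge1$ and $0<\delta\le c/R$. There is a random variable $\Xi\ge1$ with $\E\Xi^4\lesssim(1+\delta\sup_{|y|\le R}|b(y)|^2)^4$ such that, on the event $\{\sup_{t\le\delta}|\psi_t|\le R\}$,
\[
 X(\delta)\ge X_1(0)-\Xi\ln(1/\delta)\min\big(G_1(0),\,N(0)+\delta\kappa N(0)^2\big)\,.
\]
\item There is $\gamma\in(0,1/2)$ such that, for all $t\in[1,2]$,
\[
 \E\Big[\big(\Gamma(t)+(X(0)-X(t))^+\big)^2V(\psi_t)^2\Big]^{1/2}\lesssim\Gamma(0)V(\psi_0)^{1-\gamma}\,.
\]
\item For every $\varepsilon>0$ there are $K_0>0$ and $\delta\in(0,1)$, independent of $\kappa$, $\psi_0$ and $\theta_0$, such that
\[
 \E\big[\Gamma(1)V(\psi_1)\Id_{\kappa\Gamma(1)>K_0}\big]\le\varepsilon\,\Gamma(0)V(\psi_0)+\varepsilon\,\E\big[\kappa N(1-\delta)^2\big]\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:girsanov}, it suffices to show that $\Xi$ can be taken with an exponential tail when $b=0$. In that case, rescaling time gives $\theta_\delta=T_{\delta\kappa}(\delta\psi_0+\delta^{3/2}B)\theta_0$ for a Brownian motion $B$. By Lemma~\ref{lem:tube},
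\[
 u(w)=\ln\|P_ST_{\delta\kappa}(c_1w)\theta_0\|-X_1(0)-C
\]
is plurisubharmonic and nonpositive on the unit ball of $L^2([0,1];E_\C)$. We have $u(0)\ge-CG_1(0)$. Moreover, at least half of $\|\theta_0\|^2$ lies at frequencies $|n|\le2N(0)$, so one of these has $|\hat\theta_0(n)|\gtrsim\|\theta_0\|/N(0)$. With $c_2$ as in Lemma~\ref{lem:smallball}, Lemma~\ref{lem:control} gives a real $w_1$ with $\|w_1\|_{C^1}\le c_2$ and $u(w_1)\ge-C(N(0)+\delta\kappa N(0)^2)$. Normalize $u$ by the better of these two bounds, and apply Lemma~\ref{lem:smallball} with $w_0=\delta\psi_0/c_1$ and $\eta=\delta^{3/2}/c_1$.

(2) On the event in (1) we have $X_{r_j}(\delta)\le X_{r_{j+1}}(0)$ by \eqref{eq:energy}. Since $X\le X_1+C$, this gives
\[
 \Gamma(\delta)+(X(0)-X(\delta))^+\lesssim\Xi\ln(1/\delta)\,\Gamma(0)\,.
\]
Let $Y=\Gamma(t)+(X(0)-X(t))^+$ and $\psi^*=\sup_{s\le2}|\psi_s|$. Divide $[0,t]$ into $O(R)$ such steps. The Markov property and the polynomial growth of $b$ yield $\E[Y^4\Id_{\psi^*\le R}]\le(CR)^{CR}\Gamma(0)^4$. By H\"older's inequality,
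\[
 \E\big[Y^2V(\psi_t)^2\big]\le\Gamma(0)^2\big(\E V(\psi_t)^8\big)^{1/4}\sum_{R\ge1}(CR)^{CR}\,\Prb(\psi^*\ge R-1)^{1/4}\,.
\]
Replace the last exponent $1/4$ by a small positive number and use \eqref{eq:V}.

(3) By (2) and \eqref{eq:V}, the event $\{\psi^*>R\}$ contributes at most $Ce^{-c\gamma R^2}\Gamma(0)V(\psi_0)$. Fix $R$ so that this is at most $\varepsilon\Gamma(0)V(\psi_0)$. On the complement we apply (1) at time $1-\delta$, with $\delta$ so small that the conditional fourth moment of $\Xi$ is at most $C$. Writing $N=N(1-\delta)$, we obtain from \eqref{eq:LGamma} that
\[
 \Gamma(1)\le x_1+x_2\,,\qquad x_1=C\,\Xi\ln(1/\delta)N\,,\qquad x_2=C\,\Xi\,\delta\ln(1/\delta)\kappa N^2\,.
\]
Hence $\Gamma(1)\Id_{\kappa\Gamma(1)>K_0}\le2x_2+4\kappa x_1^2/K_0$, and the complement contributes at most
\[
 C_R\big(\delta\ln(1/\delta)+K_0^{-1}\ln^2(1/\delta)\big)\,\E[\kappa N^2]\,.
\]
Choose $\delta$ small and then $K_0$ large.
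\end{proof}

With these lemmas in hand, we prove Theorem~\ref{thm:main}.

\begin{proof}
For $t>0$ the solution is smooth, and it is nonzero by backward uniqueness \cite{Poon}. Lemma~\ref{lem:crude}(1) then shows that $X(t)>-\infty$ almost surely for each $t>0$. Until the last step we assume that $\theta_0$ is smooth and $X(0)>-\infty$. Let $(\mathcal F_t)$ be the filtration of $W$, and put $F(t)=\Gamma(t)V(\psi_t)$. Define the loss and the gain by
\[
 \ell(t)=\big(X(t)-X(t+1)\big)^+\,,\qquad g(t)=\big(X(t+1)-X(t)\big)^+\,.
\]

\emph{Step 1: time averages.} Let
\[
 M_T=\int_1^T\E F(t)\dd t\,,\qquad D_T=\int_0^T\E\big[\kappa N(t)^2\big]\dd t=\E\ln\frac{\|\theta_0\|}{\|\theta_T\|}\,.
\]
By Lemma~\ref{lem:crude}(2), $M_T$ is finite and $\E\ell(t)\lesssim\E F(t)$. Since $\int_1^T\ell\ge\int_1^2X-\ln\|\theta_T\|$, we get $D_T\le C'+CM_T$, where $C'$ may depend on $\kappa$ and on the initial data. Lemma~\ref{lem:crude}(3) and \eqref{eq:V} give $M_T\le\varepsilon M_T+\varepsilon D_T+C'_\varepsilon T$. So $M_T$ and $D_T$ are $O(T)$, although not yet uniformly in $\kappa$.

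For any process $Y$ with $\int_1^T\E|Y|=O(T)$, define
\[
 \ip Y\coloneqq\lim_{\alpha\downarrow0}\alpha\int_1^\infty e^{-\alpha t}\,\E Y(t)\dd t\,,
\]
where the limit is taken along a fixed ultrafilter. This average is linear, positive and invariant under time shifts. By \eqref{eq:LGamma} it is defined for $L$. Averaging the identity
\[
 g(t)+\int_t^{t+1}\kappa N^2=\ell(t)+L(t)-L(t+1)
\]
gives
\begin{equation}\label{eq:balance}
 \ip g+\ip{\kappa N^2}=\ip\ell\,.
\end{equation}
Our goal is to bound $\Theta\coloneqq1+\ip\ell$. By Lemma~\ref{lem:crude}(3), for each $\varepsilon>0$ there is $K_0$ with
\begin{equation}\label{eq:large}
 \ip{F\Id_{\kappa\Gamma>K_0}}\le\varepsilon\big(\ip F+\Theta\big)\,.
\end{equation}

\emph{Step 2: losses are small.} Fix $\varepsilon$ and this $K_0$. By Lemma~\ref{lem:crude}(2), there is $R_1$ such that $\E[\ell(t)\mid\mathcal F_t]\le\varepsilon F(t)$ when $|\psi_t|>R_1$. Suppose instead that $|\psi_t|\le R_1$ and $\kappa\Gamma(t)\le K_0$. Given $\varepsilon'>0$, choose $R\ge R_1+2$ so that $\psi$ leaves the ball of radius $R$ during $[t,t+1]$ with probability at most $\varepsilon'$. Apply Lemma~\ref{lem:key}(1) with $G=C_r\Gamma(t)$ and with $C_rK_0$ in place of $K_0$. It shows that
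\[
 \Prb\big(\ell(t)>\varepsilon'\Gamma(t)\mid\mathcal F_t\big)\le2\varepsilon'
\]
once $\Gamma(t)$ exceeds a constant. If $\varepsilon'$ is small, the second moment bound in Lemma~\ref{lem:crude}(2) then gives $\E[\ell(t)\mid\mathcal F_t]\le\varepsilon F(t)$ again. In all cases, therefore,
\[
 \E[\ell(t)\mid\mathcal F_t]\le\varepsilon F(t)+CF(t)\Id_{\kappa\Gamma(t)>K_0}+C_\varepsilon\,.
\]
Averaging, using \eqref{eq:large} and renaming $\varepsilon$, we conclude that
\begin{equation}\label{eq:loss}
 \Theta\le\varepsilon\ip F+C_\varepsilon\qquad\text{for every }\varepsilon>0\,.
\end{equation}

\emph{Step 3: gains are large.} Lemma~\ref{lem:crude}(2) gives $\ip F\lesssim\ip{FV(\psi)^{-\gamma}}$. Hence $\ip F\lesssim\ip{\Gamma\Id_{|\psi|\le R_2}}$ for a fixed $R_2$. Put $m_j(R)=\ip{G_{r_j}\Id_{|\psi|\le R}}$. On the event in Lemma~\ref{lem:doubling}, applied at time $t$ with $r=r_j$,
\[
 G_{r_{j+1}}(t)\le G_{r_j}(t+1)\Id_{|\psi_{t+1}|\le1}+g(t)+C+C\int_t^{t+1}\kappa N^2\,.
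\]
By \eqref{eq:balance}, it follows that $\pi(R)\,m_{j+1}(R)\le m_j(1)+C\Theta$. Taking $R=1$ and iterating gives $m_j(1)\lesssim(A/2)^j(m_0(1)+\Theta)$. Taking $R=R_2$, summing against $A^{-j}$ and using $m_0\le m_1$ gives
\begin{equation}\label{eq:m0}
 \ip F\lesssim m_0(1)+\Theta\,.
\end{equation}
Now apply Lemma~\ref{lem:key}(2) with $R=2$ and $G=C\Gamma(t)$, which is allowed because $X\le X_{a_0}+C$. If $|\psi_t|\le1$ and $\kappa\Gamma(t)\le K_0$, it yields
\[
 G_{a_0}(t)\le\varepsilon\Gamma(t)+C_\varepsilon\big(1+\E[g(t)\mid\mathcal F_t]\big)\,.
\]
Together with \eqref{eq:balance} and \eqref{eq:large}, this gives $m_0(1)\le2\varepsilon\ip F+C_\varepsilon\Theta$. For a small fixed $\varepsilon$, inequality \eqref{eq:m0} becomes $\ip F\lesssim\Theta$. By \eqref{eq:loss} we obtain $\Theta\le C$, where $C$ depends neither on $\kappa$ nor on the initial data.

\smallskip
\emph{Step 4: conclusion.} The limit $\lambda_\kappa\le0$ exists by Lemma~\ref{lem:met}. By Fatou's lemma and \eqref{eq:balance},
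\[
 \E[-\lambda_\kappa]\le\liminf_{T\to\infty}D_T/T\le\ip{\kappa N^2}\le C\,.
\]
For an arbitrary $\theta_0\ne0$, apply this bound to the process restarted at time $n\ge1$. We get $\E[-\lambda_\kappa\mid\mathcal F_n]\le C$ for every $n$, and the martingale convergence theorem gives $-\lambda_\kappa\le C$ almost surely.
\end{proof}

\appendix
\section{Auxiliary Results}\label{sec:app}
The first part of the following lemma is Cartan's estimate \cite[Lecture 11]{Levin}.

\begin{lemma}\label{lem:cartan}
Let $u$ be subharmonic on the disc $|\zeta|<\Lambda$, and let $m(s)=\max_{|\zeta|\le s}u$.
\begin{enumerate}
\item If $\Lambda=4$, $u\le0$ and $m(1)\ge-1$, then $|\{x\in[-1,1]\mid u(x)<-s\}|\le Ce^{-cs}$.
\item If $\Lambda\ge8$ and $|u|\le1$, then $\int_{-1}^1(m(1)-u(x))\dd x\le C/\ln\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (2)]
The function $m$ is convex in $\ln s$, so $m(4)-m(1)\le C/\ln\Lambda$. Apply (1) to a multiple of $u-m(4)$.
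\end{proof}

The next two lemmas concern plurisubharmonic functions of a Brownian path. They are in the spirit of the dimension-free estimates in \cite{CW,NSV}, and their proofs use the Gaussian rotation of Maurey and Pisier \cite{Pisier}. Below, $B$ and $B'$ are independent standard Brownian motions in $E$ on $[0,1]$.

\begin{lemma}\label{lem:lusin}
For all $R,r,\varepsilon,q>0$ there is $\eta>0$ with the following property. Let $|z|\le R$, and let $h$ be a continuous plurisubharmonic function, with values in $[-1,2]$, on the set of continuous paths with $\|\Re w\|_\infty<R+4$ and $\|\Im w\|_\infty<r$. Then there is a set $\mathcal B$ with $\Wm_z(\mathcal B)\le q$ such that $|h(w)-h(w')|\le\varepsilon$ for all real paths $w,w'\notin\mathcal B$ which start at $z$, are bounded by $R+1$, and satisfy $\|w-w'\|_\infty\le\eta$.
\end{lemma}

\begin{proof}
Extend $h$ by $0$. Let $\Pi$ denote piecewise linear interpolation on the grid of mesh $1/m$, so that $\Pi B$ and $(1-\Pi)B$ are independent. For $\zeta\in\C$ put
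\[
 B^\zeta=\Pi\Big(B\cos\frac\zeta m+B'\sin\frac\zeta m\Big)+(1-\Pi)\Big(B\cos\frac{\pi\zeta}2+B'\sin\frac{\pi\zeta}2\Big)\,.
\]
For real $\zeta$, the law of $(B^\zeta,B^{\zeta+1})$ does not depend on $\zeta$. For fixed $\Lambda$, the quantity $\sup_{|\zeta|\le\Lambda}\|B^\zeta-B\|_\infty$ tends to $0$ in probability as $m\to\infty$. Suppose that it is less than $\min(r,1)$, and that $\|z+B^\zeta\|_\infty\le R+1$ for some $\zeta\in[-1,0]$. Then $h(z+B^\zeta)$ is subharmonic on $|\zeta|<\Lambda$, and Lemma~\ref{lem:cartan}(2) gives
\[
 \int_{-1}^0\big|h(z+B^\zeta)-h(z+B^{\zeta+1})\big|\dd\zeta\le C/\ln\Lambda\,.
\]
Choosing $\Lambda$ and then $m$ large, independently of $h$, we obtain
\[
 \E\big[|h(z+B)-h(z+B^1)|\,\Id_{\|z+B\|_\infty\le R+1}\big]\le\varepsilon q/3\,.
\]
The function $\bar h(z+B)=\E[h(z+B^1)\mid B]$ depends only on $\Pi B$. Up to a dilation, it is the convolution of a bounded function with a fixed nondegenerate Gaussian in finite dimensions, so its Lipschitz constant is bounded in terms of $m$. Take $\mathcal B=\{\|w\|_\infty\le R+1,\ |h-\bar h|>\varepsilon/3\}$.
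\end{proof}

\begin{lemma}\label{lem:smallball}
There is $c_2\in(0,1/e)$ with the following property. Let $u\le0$ be plurisubharmonic on the unit ball of $L^2([0,1];E_\C)$. Let $w_0,w_1$ be real paths with $C^1$ norm at most $c_2$, and suppose that $u(w_1)\ge-1$. Then, for $0<\eta\le c_2$ and $s>0$,
\[
 \Prb\big(u(w_0+\eta B)<-s\ln(1/\eta)\,,\ \|\eta B\|_{L^2}\le2c_2\big)\le Ce^{-cs}\,.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:good}
 \Prb\big(u(w_0+\eta B)\ge-C\ln(1/\eta)\,,\ \|\eta B\|_{L^2}\le C_1c_2\big)\ge c\,,
\end{equation}
where $C_1$ does not depend on $c_2$. Let $\omega_j=(j-\frac12)\pi$ and $\phi_j(t)=\sqrt2\sin(\omega_jt)$ for $j\ge1$. Expand $B=\sum\omega_j^{-1}\xi_j\phi_j$ and $B'=\sum\omega_j^{-1}\xi_j'\phi_j$, where $\xi_j,\xi_j'$ are independent standard Gaussians in $E$. Write $w_1-w_0=\sum d_j\phi_j$. Integration by parts gives $|d_j|\lesssim c_2/\omega_j$. With $l_j=3\ln(\omega_j/\eta)$, define
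\[
 w(\zeta)=w_0+\sum_j\Big[d_j\frac{\cosh(\zeta l_j)}{\cosh(l_j/3)}+\frac\eta{\omega_j}\big(\xi_j\cosh(\zeta\ln\omega_j)+i\xi_j'\sinh(\zeta\ln\omega_j)\big)\Big]\phi_j
\]
on the strip $0\le\Re\zeta\le\frac13+\delta$, where $\delta=1/(30\ln(1/\eta))$. On this strip the ratio of hyperbolic cosines is $O(\omega_j^{1/10})$, and $\Re\zeta\le11/30$. Choose $C_0$ so that the event
\[
 \Omega=\Big\{\sum_j\omega_j^{-19/15}\big(|\xi_j|^2+|\xi_j'|^2\big)\le C_0^2\Big\}
\]
has probability at least $3/4$. On $\Omega$, the map $w(\zeta)$ is continuous on the strip and holomorphic inside it, and $\|w(\zeta)-w_0\|_{L^2}\le C_1c_2$.

We have $w(1/3)=w_1+\eta Y$, where the law of $Y$ is a fixed Gaussian measure and $\|Y\|_{L^2}\le C_0$ on $\Omega$. Let $Y^\circ$ be obtained from $Y$ by replacing $\sinh$ with $\cosh$. Its law is invariant under multiplication by complex numbers of modulus one, so the sub-mean value property gives
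\[
 \E\big[-u(w_1+\eta Y^\circ)\Id_{\|Y^\circ\|_{L^2}\le C_0}\big]\le1\,.
\]
Since $\sum_j(1-\tanh(\frac13\ln\omega_j))^2\lesssim\sum_j\omega_j^{-4/3}<\infty$, the laws of $Y$ and $Y^\circ$ are equivalent by Kakutani's theorem. So there is a fixed $C$ such that, with probability at least $1/2$, the event $\Omega$ occurs and $u(w(1/3))\ge-C$.

Seen from $1/3$, the imaginary axis has harmonic measure at least $\delta$ in the strip. On the event just found, the average of $-u(w(iy))$ with respect to normalized harmonic measure is therefore at most $C/\delta$. By Markov's inequality and Fubini's theorem, there is a deterministic $y\in\R$ with
\[
 \Prb\big(\Omega\cap\{u(w(iy))\ge-2C/\delta\}\big)\ge1/4\,.
\]
Now $(w(iy)-w_0)/\eta$ is a standard Brownian motion plus a deterministic real shift. Since $1/\cosh(l_j/3)\le2\eta/\omega_j$, the squared Cameron--Martin norm of this shift is at most $4\sum|d_j|^2\le C$. The Cameron--Martin theorem gives \eqref{eq:good}.

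Call a path $B$ good if it belongs to the event in \eqref{eq:good}, and bad if it belongs to the event in the statement. Put $B^\zeta=B\cos\pi\zeta+B'\sin\pi\zeta$. For real $\zeta$, the paths $B^\zeta$ and $B^{\zeta+1/2}$ are independent Brownian motions, so
\[
 2\,\Prb(\text{bad})\,\Prb(\text{good})=\E\big|\{\zeta\in[-1,1]\mid B^\zeta\text{ is bad and }B^{\zeta+1/2}\text{ is good}\}\big|\,.
\]
Suppose that the set on the right is nonempty. If $c_2$ is small, then $w_0+\eta B^\zeta$ lies in the unit ball for all $|\zeta|<4$. By periodicity, $u(w_0+\eta B^\zeta)\ge-C\ln(1/\eta)$ at some point of $[-1,1]$. By Lemma~\ref{lem:cartan}(1), the set then has measure at most $Ce^{-cs}$.
\end{proof}

\begin{lemma}\label{lem:met}
For all $\psi_0\in E$ and $\theta_0\in L^2_0\setminus\{0\}$, the limit \eqref{eq:lambda} exists almost surely in $[-\infty,0]$.
\end{lemma}

\begin{proof}
By \eqref{eq:V}, the diffusion \eqref{eq:sde} has a stationary distribution. By Girsanov's theorem, this distribution and all the transition probabilities are equivalent to Lebesgue measure. Over the stationary process, the unit-time solution operators of \eqref{eq:scalar} form a cocycle of compact contractions of $L^2_0$. Ruelle's multiplicative ergodic theorem \cite[Corollary 2.2]{Ruelle} shows that, almost surely, the limit along integer times exists for all initial scalars at once. It extends to real times because $\|\theta_t\|$ is nonincreasing. For any $\psi_0$, the law of $(\psi_{1+t})_{t\ge0}$ is absolutely continuous with respect to the stationary law, so we may apply this to $\theta_1$.
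\end{proof}

\begin{thebibliography}{99}

\bibitem{Batchelor} G.~K. Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1}, J. Fluid Mech. \textbf{5} (1959), 113--133.

\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection--diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields \textbf{179} (2021), 777--834.

\bibitem{CW} A.~Carbery and J.~Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. \textbf{8} (2001), 233--248.

\bibitem{CC} R.~Chemnitz and D.~Chemnitz, \emph{Mixing at the Batchelor scale for white-in-time flows}, preprint (2025).

\bibitem{Follmer} H.~F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Stochastic Differential Systems, Lect. Notes Control Inf. Sci. \textbf{69}, Springer, 1985, 156--163.

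\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.

\bibitem{Lehec} J.~Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 885--899.

\bibitem{Levin} B.~Ya. Levin, \emph{Lectures on Entire Functions}, Transl. Math. Monogr. \textbf{150}, Amer. Math. Soc., 1996.

\bibitem{MD} C.~J. Miles and C.~R. Doering, \emph{Diffusion-limited mixing by incompressible flows}, Nonlinearity \textbf{31} (2018), 2346--2359.

\bibitem{NSV} F.~Nazarov, M.~Sodin and A.~Volberg, \emph{Local dimension-free estimates for volumes of sublevel sets of analytic functions}, Israel J. Math. \textbf{133} (2003), 269--283.

\bibitem{Pisier} G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Probability and Analysis, Lecture Notes in Math. \textbf{1206}, Springer, 1986, 167--241.

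\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations \textbf{21} (1996), 521--539.

\bibitem{Rowan} K.~Rowan, \emph{Superexponential dissipation enhancement on $\T^d$}, arXiv:2509.02081.

\bibitem{Ruelle} D.~Ruelle, \emph{Characteristic exponents and invariant manifolds in Hilbert space}, Ann. of Math. \textbf{115} (1982), 243--290.

\bibitem{Stacy} D.~Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.

\end{thebibliography}

\end{document}
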